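# Lions' uniqueness and density patch problems at finite energy

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the two-dimensional inhomogeneous incompressible Navier–Stokes equations with finite energy and a bounded density that may vanish. We prove that weak solutions are unique. We then show that a density patch keeps a boundary of finite length for all time. However, for generic initial velocity, no arc of an initially smooth boundary is a graph at any positive time.

## 1. Introduction

Consider

$$\partial_t\rho+\operatorname{div}(\rho u)=0,\qquad \partial_t(\rho u)+\operatorname{div}(\rho u\otimes u)-\Delta u+\nabla P=0,\qquad \operatorname{div}u=0. \tag{1.1}$$

The domain $\Omega$ is $\mathbb T^2$, a smooth bounded connected planar domain with $u|_{\partial\Omega}=0$, or $\mathbb R^2$. The data satisfy

$$0\le\rho_0\in L^\infty,\qquad \rho_0\not\equiv0,\qquad \sqrt{\rho_0}\,u_0\in L^2. \tag{1.2}$$

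When $\Omega=\mathbb R^2$, and only then, we also assume one of the two far-field conditions of [HSWZ1]:

- **(F1)** $\rho_0$ has compact support.
- **(F2)** $\inf_x\int_{B_R(x)}\rho_0>0$ for some $R$.

These cover patches surrounded by vacuum and vacuum bubbles in a fluid.

Let $\mathcal V$ be the space of smooth divergence-free fields with compact support in $\Omega$. A *weak solution* is a pair $(\rho,u)$ with the following properties for every $T$:

- $\rho$ is bounded, nonnegative, and solves the continuity equation with datum $\rho_0$.
- $u\in L^2(0,T;H^1_{loc})$ is divergence free and vanishes on $\partial\Omega$.
- $\sqrt\rho\,u\in L^\infty(0,T;L^2)$ and $\nabla u\in L^2(0,T;L^2)$.
- With $v=u$ and $v_0=u_0$, every divergence-free $\varphi\in C_c^\infty([0,T)\times\Omega)$ satisfies

$$\iint\big[\rho v\cdot(\partial_t+u\cdot\nabla)\varphi-\nabla v:\nabla\varphi\big]+\int\rho_0v_0\cdot\varphi(0)=0. \tag{1.3}$$

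No energy inequality is required. Equation (1.3) sees $u_0$ only through its orthogonal projection onto the closure $\mathcal H$ of $\mathcal V$ in $L^2(\rho_0dx)$. We therefore assume $u_0\in\mathcal H$, without loss of generality.

P.-L. Lions [Li] constructed global weak solutions and asked two questions. Are they unique in two dimensions (p. 31)? If $\rho_0=\mathbf 1_D$ with $D$ smooth, is the regularity of $D$ preserved (p. 34)?

### Previous results

**Uniqueness.** For densities bounded away from zero, uniqueness at finite energy is due to Hao, Shao, Wei and Zhang [HSWZ2]. See also Škondrić [S] and, for bounded domains, Wang [W].

With vacuum and $u_0\in H^1$, Danchin and Mucha [DM] constructed unique strong solutions. Weak–strong uniqueness in the plane was proved in [PT, HSWZ1].

With vacuum and $u_0\in L^2$, Violini [V] proved uniqueness when $\rho_0$ is the indicator of a bounded Lipschitz domain in $\mathbb R^2$, among solutions that satisfy three further levels of time-weighted estimates. General densities with vacuum are left open in [W].

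**Patches.** For positive densities and regular velocities, boundary regularity persists. This was shown in [LZ, DZ, GG], and by Liao and Liu [LL] for small three-dimensional data. With vacuum, $C^{1,\alpha}$ regularity persists if $u_0\in H^1$ [DM, PT, HSWZ1]. Lipschitz regularity persists if $u_0\in\dot B^0_{2,1}$, by Škondrić and Violini [SV].

For $u_0\in L^2$, the best result is that the boundary keeps Hausdorff dimension one [V]. That paper leaves open whether Lipschitz regularity is actually lost and whether the perimeter can become infinite.

### New results

**Theorem 1 (uniqueness).** *For all data as above there is exactly one weak solution. It has a unique flow $X(t)$ of area-preserving homeomorphisms, and $\rho(t)\circ X(t)=\rho_0$. Moreover $u\circ X\in C([0,\infty);L^2(\rho_0dx))$, and*

$$\|\sqrt\rho\,u(t)\|_{L^2}^2+2\int_0^t\|\nabla u\|_{L^2}^2=\|\sqrt{\rho_0}\,u_0\|_{L^2}^2\qquad(t\ge0).$$

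Write $D_t=X(t)(D)$.

**Theorem 2 (finite length).** *For every $t$, the map $X(t)$ belongs to $H^s_{loc}(\Omega)$ for all $s<2$. If $D\Subset\Omega$ is a Lipschitz domain, then $\partial D_t$ has finite length. If $\partial D$ is $C^1$, then $\partial D_t$ has a tangent line outside a set of Hausdorff dimension zero.*

Call an arc a *graph* if its orthogonal projection onto some line is injective. Let $L^2_\sigma$ be the closure of $\mathcal V$ in $L^2$.

**Theorem 3 (loss of regularity).** *Let $D\Subset\Omega$ have nonempty $C^2$ boundary; for example, $D$ may be a disc. Let $\rho_0=\rho_+\mathbf 1_D+\rho_-\mathbf 1_{D^c}$, where $\rho_\pm\ge0$ are not both zero. For every $u_0$ in a dense $G_\delta$ subset of $L^2_\sigma$ and every $t>0$, no subarc of $\partial D_t$ is a graph. In particular, $D_t$ is not a Lipschitz domain near any boundary point.*

*If $\Omega=\mathbb R^2$, the same holds with $L^2_\sigma$ replaced by the closure of $\mathcal V$ in $\dot B^0_{2,q}$, for any $1<q\le2$.*

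So at finite energy the answer to Lions' first question is yes, and the answer to the second is no. Theorem 2 answers the perimeter question of [V]. Theorem 3 shows that the index $q=1$ in [SV] is sharp. We do not treat variable viscosity, dimension three, or densities on $\mathbb R^2$ that satisfy neither (F1) nor (F2).

### Method

With vacuum, the kinetic energy does not give the Ladyzhenskaya inequality on which the Eulerian uniqueness proof rests. With $L^2$ data, the $L^1_t\mathrm{Lip}$ bound used in the Lagrangian proof of [DM] is also unavailable.

We compare two solutions through the relative flow $\Phi=X_2\circ X_1^{-1}$. In two dimensions the cofactor matrix is linear, so $L^2\cap L^4$ bounds on $\nabla\Phi-I$ suffice. The terms created by incompressibility are Jacobians, and Wente's inequality controls them using only an upper bound on $\rho$.

For Theorem 3 we place $n$ vortices of amplitude $a$, at widely separated scales, around a boundary point. They cost $a\sqrt n$ in $L^2$ and turn the tangent by about $an$.

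## 2. Tools

Write $\|\cdot\|_p$ for the $L^p$ norm and $\|\cdot\|=\|\cdot\|_2$. Set $(\nabla v)_{ij}=\partial_jv_i$ and $D_tf=\partial_tf+\operatorname{div}(uf)$. Fields vanishing on $\partial\Omega$ are extended by zero. Flows on $\mathbb T^2$ are lifted to $\mathbb R^2$. Constants may depend on $\Omega$, on $\rho_0$, and on upper bounds for $T$ and for the energy norms of $u$. They never depend on a positive lower bound for the density.

**Weighted norms.** Put $\|v\|_V=\|\sqrt{\rho_0}v\|+\|\nabla v\|$. Let $V$ be the space of divergence-free $H^1_{loc}$ fields that vanish on $\partial\Omega$ and have finite norm. For any weak solution and $t\le T$,

$$\|\sqrt{\rho(t)}f\|_2+\|\sqrt{\rho(t)}f\|_4\le C\|f\|_V,\qquad \|f\|_V\le C\big(\|\sqrt{\rho(t)}f\|+\|\nabla f\|\big). \tag{2.1}$$

For $\Omega\ne\mathbb R^2$ this follows from conservation of mass and Poincaré's inequality. In the plane it is [HSWZ1, Lemma 2.4], whose proof uses only the continuity equation and $\sqrt\rho u\in L^\infty L^2$.

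The continuity equation also gives, for cutoffs $\chi$,

$$\big|\,\|\sqrt{\rho(t)}\chi\|-\|\sqrt{\rho_0}\chi\|\,\big|\le t\|\nabla\chi\|_\infty\|\sqrt\rho u\|_{L^\infty L^2}. \tag{2.2}$$

So a fixed large disc retains a definite mass on $[0,T]$. By Poincaré's inequality, bounds on $\sqrt\rho f$ and $\nabla f$ then give local $H^1$ bounds on $f$.

The space $\mathcal V$ is dense in $V$. Except under (F1), the norm is equivalent to the $H^1$ norm and this is classical. Under (F1) it is equivalent to $\|v\|_{L^2(B_1)}+\|\nabla v\|$. Density modulo constants is again classical. A constant field $\nabla^\perp\ell$, with $\ell$ linear, is the limit of $\nabla^\perp\big(\ell\,\chi(R^{-1}\log\langle x\rangle)\big)$ as $R\to\infty$.

**Jacobians.** For vector fields put

$$J(v,w)=\operatorname{cof}\nabla v:\nabla w=\{v_1,w_2\}+\{w_1,v_2\},$$

where $\{\cdot,\cdot\}$ is the Poisson bracket. If $\operatorname{div}v=0$, then $J(v,w)=-\operatorname{tr}(\nabla v\nabla w)$. For $v,w$ vanishing on $\partial\Omega$, the function $J(v,w)$ has integral zero, and Wente's inequality [CLMS] gives

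$$\Big|\int q\,J(v,w)\Big|\le C\|\nabla q\|\|\nabla v\|\|\nabla w\|. \tag{2.3}$$

Its use for the pressure in (1.1) comes from [LSZ].

**Sobolev and Stokes estimates.** If $f\in H^1(\mathbb R^2)$, or if $f\in H^1(\Omega)$ has mean zero, then

$$\|f\|_p\le C\sqrt p\,\|f\|^{2/p}\|\nabla f\|^{1-2/p}\le C\sqrt p\;t^{\frac1p-\frac12}\big(\|f\|+\sqrt t\|\nabla f\|\big), \tag{2.4}$$

with $C$ independent of $p\in[2,\infty)$ and $t>0$. We also use the standard global and local estimates for the stationary Stokes system [Ga, Ch. IV].

**Lemma 4.** *There is a linear operator $\mathcal B$ on $L^1\cap L^2$ such that $\mathcal Bf$ vanishes on $\partial\Omega$, $\operatorname{div}\mathcal Bf=f$ whenever $\int f=0$, and*

$$\|\nabla\mathcal Bf\|\le C\|f\|,\qquad \|\mathcal BJ(v,w)\|\le C\|\nabla v\|\|\nabla w\|, \tag{2.5}$$

$$\|u\cdot\nabla\mathcal Bf-\mathcal B\operatorname{div}(uf)\|\le C\|\nabla u\|_4\|f\|_{4/3}. \tag{2.6}$$

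*Here $u,v,w$ vanish on $\partial\Omega$, $u$ is Lipschitz and divergence free, and $\mathcal B\operatorname{div}$ is defined by duality.*

*Proof.* On $\mathbb T^2$ and $\mathbb R^2$, take $\mathcal B=\nabla\Delta^{-1}$.

In a bounded domain, take a partition of unity $\chi_j$ on $\overline\Omega$, subordinate to open sets whose intersections with $\Omega$ are star-shaped with respect to discs. Let $\theta_j$ be bump functions of integral one in those discs. Bogovskii's operator $\mathcal B_j$ has kernel

$$(x-y)\int_1^\infty\theta_j(y+r(x-y))\,r\,dr.$$

It preserves support in the closed star-shaped piece, satisfies $\operatorname{div}\mathcal B_jf=f-\theta_j\int f$, and is pseudodifferential of order $-1$ [CM]. Choose $w_j\in C_c^\infty(\Omega)$ with $\operatorname{div}w_j=\theta_j-\theta_1$, and set

$$\mathcal Bf=\sum_j\Big(\mathcal B_j(\chi_jf)+w_j\int\chi_jf\Big).$$

In each case $\mathcal B$ has order $-1$, so (2.5) follows from (2.3).

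The kernel $K$ of $\mathcal B$ satisfies $|K|\le C|x-y|^{-1}$ and $|\nabla_yK|\le C|x-y|^{-2}$. The function $(\nabla_x+\nabla_y)K$ is $O(|x-y|^{-1})$ in a bounded domain and zero otherwise. For smooth $f$, integration by parts shows that the commutator in (2.6) has kernel

$$(u(y)-u(x))\cdot\nabla_yK+u(x)\cdot(\nabla_x+\nabla_y)K.$$

By Morrey's inequality this is at most $C\|\nabla u\|_4|x-y|^{-3/2}$. The Hardy–Littlewood–Sobolev inequality and density give (2.6). ∎

## 3. Every weak solution has a flow

We first regard (1.3) as a linear equation for $v$.

**Proposition 5.** *Let $(\rho,u)$ be a weak solution and $v_0\in\mathcal H$. Then (1.3) has exactly one solution $v\in L^2(0,T;V)$ with $\sqrt\rho v\in L^\infty L^2$. It has the following properties.*

*(i) $\|\sqrt\rho v(t)\|\le\|\sqrt{\rho_0}v_0\|$, and $D_t(\rho v)=\Delta v-\nabla q=\sqrt\rho\,h$ with $\sqrt t\,(h,\nabla^2v,\nabla q)\in L^2(0,T;L^2)$.*

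*(ii) If $v_0\in\mathcal V$, then $\|\nabla v(t)\|\le C\|\nabla v_0\|$.*

*(iii) Suppose $v_0\in\mathcal V$ is supported in a disc $Q\subset\Omega$ with $\int_Q\rho_0>0$, and $|\int\rho_0v_0\cdot\varphi|\le\kappa\|\varphi\|_{H^1(Q)}$ for all $\varphi$. Then*

$$\|\sqrt\rho v(t)\|^2+\int_t^T\|\nabla v\|^2\le C_Q\,\kappa^2/t.$$

*Proof.* Choose smooth, compactly supported, divergence-free $u^n\to u$ in $L^2(0,T;V)$. Choose uniformly bounded $0\le\rho_0^n\in C_c^\infty(\Omega)$ converging to $\rho_0$ in $L^1_{loc}$. Let $\rho^n$ be the transport of $\rho_0^n$ by $u^n$. By the DiPerna–Lions stability theorem [DL], $\rho^n\to\rho$ in $C([0,T];L^p_{loc})$ for all $p<\infty$. Its growth condition holds because $u/\langle x\rangle\in L^2(0,T;L^3)$.

Put $\sigma=\rho^n+\delta$ with $0<\delta\le1$, and $D_t^n=\partial_t+u^n\cdot\nabla$. For divergence-free $H^1$ data vanishing on $\partial\Omega$, the nondegenerate problem

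$$\sigma D^n_tv-\Delta v+\nabla q=\sigma F,\qquad\operatorname{div}v=0,\qquad v|_{\partial\Omega}=0$$

has a solution in $H^1_tL^2\cap L^2_tH^2$, by Galerkin's method. It satisfies

$$\tfrac12\tfrac d{dt}\|\sqrt\sigma v\|^2+\|\nabla v\|^2=\int\sigma F\cdot v. \tag{3.1}$$

Now test with $D_t^nv$. After integration by parts, the error terms are bounded by

$$C\int|\nabla u^n||\nabla v|^2+\Big|\int qJ(u^n,v)\Big|\le C\|\nabla u^n\|\|\nabla v\|\big(\|\nabla^2v\|+\|\nabla q\|\big).$$

The Stokes estimate $\|\nabla^2v\|+\|\nabla q\|\le C\|\sqrt\sigma(D^n_tv-F)\|$ then gives

$$\tfrac d{dt}\|\nabla v\|^2+c\|(\sqrt\sigma D_t^nv,\nabla^2v,\nabla q)\|^2\le C\|\nabla u^n\|^2\|\nabla v\|^2+C\|\sqrt\sigma F\|^2. \tag{3.2}$$

The constants are independent of $n$ and $\delta$. The same estimates hold for the backward problem.

*Existence.* Take $F=0$, $\delta=1/n$, and data $v_0^n\in\mathcal V$ with $\sqrt{\sigma(0)}v_0^n\to\sqrt{\rho_0}v_0$ in $L^2$. If $v_0\in\mathcal V$, take $v_0^n=v_0$. Apply Gronwall's lemma to (3.2), with and without the weight $t$. Together with (3.1), this gives the bounds in (i) and (ii) for the approximations $v^n$. These are bounded in $L^2H^1_{loc}$, while $\sigma$ and $\sigma u^n$ converge strongly in $L^2_{loc}$. A weak limit therefore solves (1.3) and satisfies (i) and (ii).

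For (iii), solve the backward problem with $F=0$ and $\phi(t)=v^n(t)$. Then

$$\|\sqrt\sigma v^n(t)\|^2=\int\sigma(0)v_0\cdot\phi(0)\le(\kappa+o(1))\|\phi(0)\|_{H^1(Q)}\le C_Q(\kappa+o(1))\,t^{-1/2}\|\sqrt\sigma v^n(t)\|.$$

Use (3.1) on $[t,T]$ and pass to the limit.

*Uniqueness.* Let $v$ have zero datum, and fix $F\in C_c^\infty((0,T)\times\Omega)$. Solve

$$-\sigma D_t^n\phi-\Delta\phi+\nabla q=\sigma F,\qquad\operatorname{div}\phi=0,\qquad\phi|_{\partial\Omega}=0,\qquad\phi(T)=0.$$

By (3.2), $\sqrt\sigma D^n_t\phi$ is bounded in $L^2L^2$ and $\nabla\phi$ is bounded in $L^2(L^2\cap L^4)$, uniformly in $n$ and $\delta$. Since $\rho\,u\otimes v\in L^2L^{4/3}$ by (2.1), $\phi$ is admissible in (1.3) by density. For any divergence-free test field $\tilde v$ we obtain

$$\iint\sigma F\cdot\tilde v=\iint(\rho v-\sigma\tilde v)\cdot D_t^n\phi+\iint\rho v\cdot\big((u-u^n)\cdot\nabla\phi\big)+\iint\nabla(\tilde v-v):\nabla\phi.$$

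Let $n\to\infty$ with $\delta$ fixed. The middle term tends to zero by (2.1). By dominated convergence, the $L^2L^2$ norm of $(\rho v-\sigma\tilde v)/\sqrt\sigma$ has limit at most

$$\|\sqrt\rho(v-\tilde v)\|_{L^2L^2}+\sqrt\delta\,\|\tilde v\|_{L^2L^2}.$$

Letting $\delta\to0$ gives $|\iint\rho F\cdot\tilde v|\le C_F\|v-\tilde v\|_{L^2V}$. Letting $\tilde v\to v$ gives $\rho v=0$. Then (1.3) gives $\nabla v=0$, and (2.1) gives $v=0$. ∎

Apply the proposition with $v=u$, and write $h=\sqrt\rho\,\dot u$. **Every** weak solution thus satisfies

$$N(t):=\|\nabla u\|+\sqrt t\,\big(\|\sqrt\rho\dot u\|+\|\nabla^2u\|+\|\nabla P\|\big)\in L^2(0,T).$$

By (2.4) and the Cauchy–Schwarz inequality, for $2\le p<\infty$,

$$\|\nabla u(t)\|_p\le C\sqrt p\,t^{\frac1p-\frac12}N(t),\qquad \int_s^t\|\nabla u\|_p\le Cp\,t^{1/p}\|N\|_{L^2(s,t)}. \tag{3.3}$$

**The flow.** The following argument is in the spirit of Chemin and Lerner [CL]. Trajectories exist globally, since $u$ is $\frac12$-Hölder in space with a time-integrable constant. By Morrey's inequality, the distance $d$ between two trajectories satisfies $|d'|\le C\|\nabla u\|_p\,d^{1-2/p}$, uniformly in $p\ge4$. Hence

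$$|d(t)^{2/p}-d(s)^{2/p}|\le C\|N\|_{L^2(s,t)}.$$

Divide $[0,T]$ into finitely many intervals on which the right side is at most $1/2$. Letting $p\to\infty$ gives forward and backward uniqueness of trajectories. Taking $p=2\log(1/d(s))$ gives local Hölder continuity in the starting point.

So $X(t)$ is a homeomorphism of $\Omega$. The flows of the mollified fields, and their inverses, converge locally uniformly to $X$ and $X^{-1}$. In particular $X(t)$ preserves area.

The commutator lemma of [DL] now gives

$$\partial_t(f\circ X)=(D_tf)\circ X\qquad\text{if }f\in L^2_{loc},\ D_tf\in L^1_{loc}. \tag{3.4}$$

Thus $\rho\circ X=\rho_0$, and $U=u\circ X$ belongs to $H^1_{loc}((0,T];L^2(\rho_0))$.

For $\varphi\in\mathcal V$, (1.3) shows that $\int\rho_0U(t)\cdot\varphi\circ X(t)\to\int\rho_0u_0\cdot\varphi$ as $t\to0$. Also $\varphi\circ X(t)\to\varphi$ in $L^2$. Since $u_0\in\mathcal H$ and $\|U(t)\|_{L^2(\rho_0)}\le\|u_0\|_{L^2(\rho_0)}$, we conclude that

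$$U(t)\to u_0\quad\text{strongly in }L^2(\rho_0)\text{ as }t\to0. \tag{3.5}$$

Finally, $\int\rho\dot u\cdot u=-\|\nabla u\|^2$ by density of $\mathcal V$ in $V$. So every weak solution satisfies the energy equality.

**Distortion.** Let $\Lambda(t,x)=\int_0^t|\nabla u|(s,X(s,x))\,ds$ and $\varepsilon=\|N\|_{L^2(0,t)}$. By (3.3), $\|\Lambda\|_{kp}^k\le(C\varepsilon kp)^kt^{1/p}$. Summing the exponential series gives

$$\|e^{\Lambda(t)}-1\|_p\le t^{1/p}\qquad\text{if }p\ge2\text{ and }p\varepsilon\le c. \tag{3.6}$$

The same proof applies to the mollified fields, and to the sum of the functions $\Lambda$ of two solutions.

## 4. One solution with second-order estimates

The estimates in this section are essentially known. They follow Hoff's method [Ho], as adapted in [HSWZ1, W]. We need a form that is local in time.

**Proposition 6.** *There is a weak solution for which $\dot u=\partial_tu+u\cdot\nabla u$ lies in $L^2_{loc}((0,\infty);H^1_{loc})$, vanishes on $\partial\Omega$, and satisfies, for $0\le s<T$,*

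$$\sup_{s<t<T}(t-s)\|\nabla u\|^2+\int_s^T\!\Big[(t-s)\big(\|\sqrt\rho\dot u\|^2+\|\nabla u\|_\infty^2\big)+(t-s)^2\|\nabla\dot u\|^2\Big]dt\le C\int_s^T\|\nabla u\|^2. \tag{4.1}$$

*Proof.* Approximate the data by $\rho_0^n+1/n$ and $u_0^n\in\mathcal V$, as in Section 3. These data have global strong solutions, smooth for $t>0$ [LS, D1]. We first prove (4.1) for them. Put $\alpha=\|\nabla u\|$, $\beta=\|\sqrt\rho\dot u\|$ and $\gamma=\|\nabla\dot u\|$.

The bounds on $\alpha$ and $\beta$ follow from (3.2).

Next apply $D_t$ to the momentum equation and test with $\dot u$, which vanishes on $\partial\Omega$. Use $\operatorname{div}\dot u=-J(u,u)$ and $D_tJ(u,u)=2J(u,\dot u)$. For $\Psi=\frac12\beta^2+\int PJ(u,u)$, this gives

$$\Psi'+\gamma^2\le3\int PJ(u,\dot u)+C\int|\nabla u|^2|\nabla\dot u|\le C\alpha\beta\gamma.$$

By (2.3) and the Stokes estimate, $-C\alpha^4\le\Psi\le\beta^2+C\alpha^4$. Multiplying by $(t-s)^2$ and integrating gives the bound on $\gamma$.

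For the Lipschitz bound we claim that, for $r\le r_0(\Omega)$,

$$\|\nabla u\|_\infty\le C(r^{-1}\alpha+\beta+r\gamma). \tag{4.2}$$

Let $m$ be the mean of $\dot u$ on $B=B_r(x)$. In the Lorentz space $L^{2,1}(B)$, the Sobolev–Poincaré inequality bounds $\rho(\dot u-m)$ by $Cr\gamma$. Also

$$\|\rho m\|_{L^{2,1}(B)}\le C|m|\,\|\rho\|_{L^1(B)}^{1/2}=C\|\sqrt\rho\,m\|_{L^2(B)}\le C(\beta+r\gamma).$$

Let $u'$ solve the Stokes system with force $-\rho\dot u\mathbf 1_B$, in $\Omega$ if $\Omega$ has a boundary and in $\mathbb R^2$ otherwise. Interpolating the $W^{2,p}$ estimates bounds $\nabla^2u'$ in $L^{2,1}$. Hence $\|\nabla u'\|_\infty\le C(\beta+r\gamma)$.

The field $u-u'$ solves the homogeneous Stokes system in $B\cap\Omega$. The local estimate gives $|\nabla(u-u')(x)|\le Cr^{-1}\|\nabla(u-u')\|_{L^2(B\cap\Omega)}$. This proves (4.2). Taking $r=\min(r_0,\sqrt{t-s})$ completes (4.1) for the approximations.

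To pass to the limit we use the following fact, which will be needed again.

> **(C)** On a compact time interval $I$, suppose the densities are uniformly bounded, $u^n$ is bounded in $L^\infty(I;H^1_{loc})$, and $\dot u^n$ is bounded in $L^2(I;H^1_{loc})$. Then $u^n$ is relatively compact in $L^2(I;C^1_{loc})$.

Indeed, $u^n$ is bounded in $L^2W^{2,4}_{loc}$ by the interior Stokes estimate, and $\partial_tu^n$ is bounded in $L^2L^2_{loc}$. So the Aubin–Lions lemma applies.

By (4.1) and (2.2), (C) applies away from $t=0$. Near $t=0$, both $\rho^nu^n$ and $\rho^nu^n\otimes u^n$ are bounded in $L^\infty L^1_{loc}$. Hence a subsequence converges to a weak solution.

The weak limit of $(\rho^n)^2$ also solves the continuity equation, so it equals $\rho^2$ by (3.4). Thus $\rho^n\to\rho$ strongly in $L^2_{loc}$. The limit satisfies the energy equality by Section 3, so lower semicontinuity forces $\nabla u^n\to\nabla u$ strongly in $L^2(0,T;L^2)$. Therefore (4.1) passes to the limit. ∎

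## 5. Proof of Theorem 1

Only uniqueness remains. Let $(\rho_1,u_1)$ be the solution of Proposition 6, and let $(\rho_2,u_2)$ be any weak solution with the same data. Choose $T\le1$ so that $\|N_1\|_{L^2(0,T)}+\|N_2\|_{L^2(0,T)}\le\varepsilon$, where $\varepsilon$ is small. Constants below are independent of $T$, $\varepsilon$ and $p$. By (4.1),

$$\|\sqrt t\,\nabla u_1\|_{L^\infty L^2}+\|\sqrt t\,\nabla u_1\|_{L^2L^\infty}+\|t\nabla\dot u_1\|_{L^2L^2}\le C\varepsilon. \tag{5.1}$$

In this section $D_t$ is the material derivative along $u_1$. Define

$$\Phi=X_2\circ X_1^{-1},\qquad\xi=\Phi-\mathrm{id},\qquad z=u_2\circ\Phi-u_1,\qquad G=(\nabla u_2)\circ\Phi.$$

Then $\Phi$ preserves area, $\rho_2\circ\Phi=\rho_1$, and $D_t\xi=z$. In a bounded domain, $\xi$ and $z$ vanish outside $\Omega$.

### Step 1. Bounds on the relative flow

For the mollified fields, $\nabla\Phi\circ X_1=\nabla X_2(\nabla X_1)^{-1}$, so $|\nabla\xi|\circ X_1\le C(e^{\Lambda_1+\Lambda_2}-1)$. By (3.6) and passage to the limit,

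$$\|\nabla\xi(t)\|_2\le Ct^{1/2},\qquad\|\nabla\xi(t)\|_4\le Ct^{1/4},\qquad\det\nabla\Phi=1. \tag{5.2}$$

Since $\Phi\in W^{1,4}_{loc}$ preserves area, the chain rule holds for $f\circ\Phi$ with $f\in H^1_{loc}$, by approximating $f$. In particular

$$\nabla z=G-\nabla u_1+G\nabla\xi. \tag{5.3}$$

By (3.3) and (5.2), $\|G\nabla\xi\|\le\|G\|_4\|\nabla\xi\|_4\le CN_2$. Together with (3.5), this shows that

$$Y(t)=\sup_{s\le t}\|\sqrt{\rho_1}z(s)\|^2+\int_0^t\|\nabla z\|^2$$

is finite and continuous, with $Y(0)=0$. Shrink $T$ so that $Y\le1$.

Let $X_{s,t}=X_1(s)\circ X_1(t)^{-1}$ for $0<s<t$. As observed in [HSWZ2], (5.1) bounds its Lipschitz constant by $\exp\big(C\varepsilon\sqrt{\log(t/s)}\big)\le C(t/s)^{1/4}$. Take the gradient of

$$\xi(t)=\xi(\tau)\circ X_{\tau,t}+\int_\tau^tz(s)\circ X_{s,t}\,ds$$

and let $\tau\to0$, using (5.2). This gives $\|\nabla\xi(t)\|\le C\int_0^t(t/s)^{1/4}\|\nabla z(s)\|\,ds$. The Cauchy–Schwarz and Hardy inequalities yield

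$$\frac{\|\nabla\xi(t)\|^2}{t}+\int_0^t\frac{\|\nabla\xi(s)\|^2}{s^2}\,ds\le CY(t). \tag{5.4}$$

### Step 2. The equation for $z$

Set $\dot z=\dot u_2\circ\Phi-\dot u_1$ on $\{\rho_1>0\}$. Apply Piola's identity

$$(\operatorname{div}S)\circ\Phi=\operatorname{div}\big((S\circ\Phi)\operatorname{cof}\nabla\Phi\big)$$

to $S=\nabla u_2-P_2I\in H^1_{loc}$. In two dimensions, $\operatorname{cof}\nabla\Phi=I+\operatorname{cof}\nabla\xi$. By (5.3), for almost every $t$ and all $\varphi\in\mathcal V$,

$$\int\rho_1\dot z\cdot\varphi+\int\nabla z:\nabla\varphi=\mathcal E(\varphi), \tag{5.5}$$

where

$$\mathcal E(\varphi)=\int G(\nabla\xi-\operatorname{cof}\nabla\xi):\nabla\varphi+\int(P_2\circ\Phi)\,J(\xi,\varphi).$$

For $p\ge8$ put $R_p=\sqrt p\,N_2\,Y^{\frac12-\frac2p}$. We claim that

$$\big\||G||\nabla\xi|\big\|\le CR_p,\qquad|\mathcal E(\varphi)|\le CR_p\|\nabla\varphi\|. \tag{5.6}$$

Interpolating between (5.4) and the $L^4$ bound in (5.2) gives

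$$\|\nabla\xi\|_{\frac{2p}{p-2}}\le\|\nabla\xi\|_2^{1-4/p}\|\nabla\xi\|_4^{4/p}\le Ct^{\frac12-\frac1p}Y^{\frac12-\frac2p}.$$

By (3.3), $\|G\|_p\le C\sqrt p\,t^{\frac1p-\frac12}N_2$. The powers of $t$ cancel, and the first bound in (5.6) follows.

For the pressure, in a bounded domain we first extend $P_2$ to the plane with a comparable Dirichlet integral. Write $P_2=P^\flat+P^\sharp$, where $P^\flat$ is the mollification of $P_2$ at scale $\sqrt t$.

Since $\|P^\sharp\|+\sqrt t\|\nabla P^\sharp\|\le CN_2$, (2.4) shows that $P^\sharp\circ\Phi$ satisfies the same $L^p$ bound as $G$. Its contribution is estimated in the same way.

For the other part,

$$\|\nabla(P^\flat\circ\Phi)\|\le\|\nabla P^\flat\|+\|\nabla P^\flat\|_\infty\|\nabla\xi\|\le C\|\nabla P_2\|.$$

By (2.3) and (5.4), its contribution is at most $CN_2Y^{1/2}\|\nabla\varphi\|$. This proves (5.6). By density, $\mathcal E$ and (5.5) extend to all $\varphi\in V$.

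### Step 3. Correcting the divergence

We have $\operatorname{cof}\nabla\Phi:\nabla(u_2\circ\Phi)=(\operatorname{div}u_2)\circ\Phi=0$. With (5.3), this gives

$$\operatorname{div}z=\operatorname{tr}(G\nabla\xi)=-J(\xi,u_1)-J(\xi,z).$$

Set

$$b_1=-\mathcal BJ(\xi,u_1),\qquad b_2=-\mathcal BJ(\xi,z),\qquad b=b_1+b_2.$$

Lemma 4, (5.1), (5.4) and (5.6) give

$$\|\nabla b\|\le CR_p,\qquad\|b_1\|\le C\varepsilon Y^{1/2},\qquad\|b_2\|\le C\sqrt t\,Y^{1/2}\|\nabla z\|. \tag{5.7}$$

By (2.1), $z-b\in V$ for almost every $t$.

Only $b_1$ will be differentiated in time. This is why no bound on $\nabla\dot u_2$ is needed.

Between positive times the flow of $u_1$ is bi-Lipschitz with Jacobian one, so it preserves Poisson brackets. Differentiating in its Lagrangian coordinates gives

$$D_tJ(\xi,u_1)=J(z,u_1)+J(\xi,\dot u_1).$$

For $f=J(\xi,u_1)$ we have $\|f\|_{4/3}\le C\|\nabla\xi\|\|\nabla u_1\|_4$ and

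$$D_t\mathcal Bf=\mathcal BD_tf+\big(u_1\cdot\nabla\mathcal Bf-\mathcal B\operatorname{div}(u_1f)\big).$$

Lemma 4 therefore gives

$$\|D_tb_1\|\le C\|\nabla z\|\|\nabla u_1\|+C\,\frac{\|\nabla\xi\|}t\Big(t\|\nabla\dot u_1\|+t\|\nabla u_1\|_4^2\Big).$$

By (2.4) and (5.1), $t\|\nabla u_1\|_4^2\le CN_1$. Hence (5.1) and (5.4) imply

$$\int_0^t\|D_tb_1\|\le C\varepsilon Y(t)^{1/2}. \tag{5.8}$$

### Step 4. Closing the estimate

Take $\varphi=z-b$ in (5.5). By (3.4), $\sqrt{\rho_0}\,z\circ X_1$ and $b_1\circ X_1$ are locally absolutely continuous in $L^2$ for $t>0$. Thus

$$\frac d{dt}\int\rho_1\Big(\frac{|z|^2}2-z\cdot b_1\Big)+\|\nabla z\|^2=\int\nabla z:\nabla b+\mathcal E(z-b)+\int\rho_1\dot z\cdot b_2-\int\rho_1z\cdot D_tb_1.$$

We estimate the terms as follows.

- The first two terms on the right total at most $\frac12\|\nabla z\|^2+CR_p^2$.
- Since $\sqrt t\|\sqrt{\rho_1}\dot z\|\le N_1+N_2$, the time integral of the third is at most $C\varepsilon Y(t)$, by (5.7).
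- The time integral of the fourth is at most $C\varepsilon Y(t)$, by (5.8).
- On the left, $|\int\rho_1z\cdot b_1|\le C\varepsilon Y(t)$, which tends to zero as $t\to0$.

For small $\varepsilon$ we can absorb the terms $C\varepsilon Y$ and obtain

$$Y(t)\le Cp\int_0^tN_2^2\,Y^{1-4/p}\,ds\qquad(p\ge8).$$

We finish with Yudovich's argument. Integrating this inequality gives $Y(T)\le(4C\varepsilon^2)^{p/4}$. If $4C\varepsilon^2<1$, letting $p\to\infty$ gives $Y=0$. Hence $z=0$ and $\xi=0$, and the two solutions agree on $[0,T]$.

Suppose they agree up to a maximal finite time $T_*$. By continuity of $u_i\circ X_i$ in $L^2(\rho_0)$, both restart at $T_*$ as weak solutions with the same data. Condition (F1) persists by continuity of the flow, and (F2) persists by (2.2). The local result extends the agreement beyond $T_*$, a contradiction. ∎

From now on, every weak solution satisfies (4.1).

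## 6. Proof of Theorem 2

Fix $t$. Given $p<\infty$, apply (3.6) on a sufficiently short initial interval and the Lipschitz bound of (4.1) afterwards. This shows that $e^{\Lambda(t)}\in L^p_{loc}$. It also shows that $M(s)=\nabla X(s)$ is bounded in $L^p_{loc}$ for $s\le t$.

Put $A(s)=\nabla u(s)\circ X(s)$. By the chain rule, $\partial_sM=AM$. For compact $K\subset\Omega$ and $1<r<2$, Hölder's inequality gives

$$\|A(s)\|_{L^r(K)}\le CN(s),\qquad\|\nabla A(s)\|_{L^r(K)}\le C\|\nabla^2u(s)\|\le Cs^{-1/2}N(s).$$

Consequently, for $0<\sigma<1$ and small $y$,

$$\|A(s,\cdot+y)-A(s,\cdot)\|_{L^r(K)}\le C|y|^\sigma s^{-\sigma/2}N(s).$$

The right side is integrable on $(0,t)$. Duhamel's formula gives

$$|M(t,x+y)-M(t,x)|\le e^{\Lambda(t,x)+\Lambda(t,x+y)}\int_0^t|A(s,x+y)-A(s,x)|\,ds.$$

By Hölder's inequality again, $M(t)$ lies locally in $B^\sigma_{r,\infty}$ for all $r<2$ and $\sigma<1$. Sobolev embedding gives $M(t)\in H^\sigma_{loc}$ for every $\sigma<1$. This is the first assertion.

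Let $\gamma$ be an arclength parametrization of a component of $\partial D$. For $p\ge2$ and $1-1/p<\sigma<1$, the trace on a Lipschitz curve is bounded from $H^\sigma$ to $L^p$. Apply this to the gradients of mollifications of $X(t)$. We get $X(t)\circ\gamma\in W^{1,p}$ for all $p<\infty$. In particular $\partial D_t$ has finite length.

For $\sigma$ close to one, an $H^\sigma$ function has $L^4$-Lebesgue points outside a set of dimension at most $2-2\sigma$ [AH, §§5.1, 6.2]. So $M(t)$ has such points outside a set of dimension zero. At each of them, Morrey's inequality shows that $X(t)$ is differentiable, and its derivative has determinant one. Since $X(t)$ is locally Hölder, the image of the exceptional set also has dimension zero. This gives the tangent lines. ∎

## 7. Proof of Theorem 3

For $v\in L^2_\sigma$, let $u_v$ and $X_v$ be the velocity and flow with data $(\rho_0,v)$. Fix a point of $\partial D$ and take it as the origin. Put $G_v(t)=\nabla u_v(t,X_v(t,0))$.

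The direction $e_\theta=(\cos\theta,\sin\theta)$ of a material vector at this particle obeys

$$\theta'=e_\theta^\perp\cdot G_v(t)e_\theta. \tag{7.1}$$

Applying (4.1) on $(t/2,2t)$ gives

$$\int_t^{2t}\|\nabla u\|_\infty\le C\Big(\int_{t/2}^{2t}\|\nabla u\|^2\Big)^{1/2}\qquad(t\le\tfrac12). \tag{7.2}$$

If $v\in\mathcal V$, Proposition 5(ii) and dyadic summation give $\nabla u_v\in L^1(0,1;C_b)$. The flow is then $C^1$, and (7.1) has an increasing time-one map $F_v:\mathbb R\to\mathbb R$. Moreover $F_v-\mathrm{id}$ is bounded.

**Lemma 7.** *If $v_n\rightharpoonup v$ in $L^2_\sigma$, then $X_{v_n}(\cdot,x)\to X_v(\cdot,x)$ uniformly on $[0,1]$ for each $x\in\Omega$. Also $G_{v_n}\to G_v$ in $L^2(\tau,1)$ for each $\tau>0$.*

*Proof.* By the compactness argument of Section 4, every subsequence of the solutions has a further subsequence converging to a weak solution with data $(\rho_0,v)$. By Theorem 1, $u_{v_n}\to u_v$ in $L^2(\tau,1;C^1_{loc})$. By (3.3), $u_{v_n}$ is bounded in $L^{5/4}(0,1;W^{1,4}_{loc})$, so it also converges in $L^1(0,1;C^0_{loc})$. Since the trajectories of $u_v$ are unique, both assertions follow. ∎

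### One vortex

Let $\bar\rho$ equal $\rho_+$ on the tangent half-plane of $D$ at $0$, and $\rho_-$ on the other half-plane. Choose $g\in C_c^\infty((\frac12,1))$ with

$$\int rg(r)\,dr=0,\qquad\int g(r)\,dr=\frac4{\rho_++\rho_-}.$$

Set $\phi(y)=g(|y|)\,y^\perp/|y|$ and $\phi_\lambda(x)=\lambda^{-1}\phi(x/\lambda)$. For small $\lambda$, the field $\phi_\lambda$ lies in $\mathcal V$, and its $L^2$ norm is independent of $\lambda$. The first condition on $g$ gives $\int\bar\rho\phi=0$.

**Lemma 8.** *For each $K$ there is $a_0>0$ with the following property. Suppose $v\in\mathcal V$, $\|v\|\le K$, $0<a\le a_0$, and*

$$0<\lambda\le\tau\le a^4(1+\|v\|_{H^1})^{-2}.$$

*Then, for the datum $v+a\phi_\lambda$, every solution of (7.1) satisfies $\theta(\tau)-\theta(0)\ge a/2$.*

*Proof.* Take any sequence of admissible parameters with $a\to0$. Write $u$ and $G$ for the corresponding $u_{v+a\phi_\lambda}$ and $G_{v+a\phi_\lambda}$. Let $\mathsf R$ be the matrix with $\mathsf Ry=y^\perp$. It suffices to prove, along a subsequence, that

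$$\int_0^\tau|G|\le Ca,\qquad a^{-1}\int_0^\tau G\to\mathsf R. \tag{7.3}$$

Indeed, (7.1) then gives $\theta(\tau)-\theta(0)=a+o(a)$ uniformly in $\theta(0)$. This rules out a sequence of counterexamples.

*Localization in time.* As in Danchin's dynamic interpolation [D2], we split the solution using the linear equation. By Proposition 5, $u=u'+au''$, where $u'$ and $u''$ solve (1.3) with data $v$ and $\phi_\lambda$. For $t\le1$,

$$\|u'(t)\|_V\le Ca^2\tau^{-1/2},\qquad\|\nabla u''(t)\|\le C/\lambda,\qquad\|\sqrt\rho u''(t)\|\le C.$$

Fix a small disc $Q$ centred at $0$. Since $\partial D$ is $C^2$, the set $\{\rho_0\ne\bar\rho\}\cap B_\lambda$ has area $O(\lambda^3)$. Using $\int\bar\rho\phi=0$ and Poincaré's inequality, we get

$$\Big|\int\rho_0\phi_\lambda\cdot\varphi\Big|\le C\lambda\|\nabla\varphi\|_{L^2(Q)}+C\lambda^{5/4}\|\varphi\|_{L^4(Q)}\le C\lambda\|\varphi\|_{H^1(Q)}.$$

Proposition 5(iii) gives $\|\sqrt\rho u''(t)\|^2+\int_t^1\|\nabla u''\|^2\le C\lambda^2/t$. Hence, by (7.2),

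$$\int_t^{2t}\|\nabla u\|_\infty\le Ca^2\sqrt{t/\tau}+Ca\min\big(\sqrt t/\lambda,\ \lambda/\sqrt t\big).$$

Dyadic summation gives, for every $L\ge1$,

$$\int_0^\tau\|\nabla u\|_\infty\le Ca,\qquad\int_{[0,\tau]\setminus[\lambda^2/L,\,L\lambda^2]}\|\nabla u\|_\infty\le C\big(a^2+aL^{-1/2}\big). \tag{7.4}$$

This proves the first part of (7.3).

*Rescaling.* Put $w(t,y)=a^{-1}\lambda u(\lambda^2t,\lambda y)$ and $\varrho(t,y)=\rho(\lambda^2t,\lambda y)$. These solve (1.1) with a factor $a$ in front of both transport terms, on domains that exhaust the plane.

The part of $w$ coming from $u'$ is $O(a)$ in $L^4(Q/\lambda)$, and its gradient is $O(a)$ in $L^2$. The other part $w''$ satisfies

$$\|\nabla w''(t)\|\le C,\qquad\|\sqrt\varrho\,w''(t)\|\le C\min(1,t^{-1/2}).$$

Since $\partial_t\varrho=-a\operatorname{div}(\varrho w)$, we have $\varrho(t)\rightharpoonup\bar\rho$ uniformly on bounded time intervals. So the unit disc retains a definite mass, and $w$ is bounded in $L^\infty_{loc}([0,\infty);H^1_{loc})$.

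Estimate (4.1) is invariant under this rescaling, with $\dot w=\partial_tw+aw\cdot\nabla w$. By the argument for (C), a subsequence converges in $L^2_{loc}((0,\infty);C^1_{loc})$. The limit $\bar w$ is a weak solution on $\mathbb R^2$ of

$$\partial_t(\bar\rho\bar w)-\Delta\bar w+\nabla q=0,\qquad\operatorname{div}\bar w=0,\qquad\bar\rho\bar w|_{t=0}=\bar\rho\phi.$$

It satisfies $\nabla\bar w\in L^\infty(0,\infty;L^2)\cap L^1(0,\infty;L^\infty)$ and $\|\bar\rho\bar w(t)\|\le Ct^{-1/2}$.

The rescaled trajectory of the origin solves $y'=aw(t,y)$. By (7.4) and the local $H^1$ bound, it tends to zero on bounded time intervals. Also $\tau/\lambda^2\to\infty$. Using (7.4) for the tails, we find

$$a^{-1}\int_0^\tau G\to\Gamma(0),\qquad\text{where }\Gamma=\int_0^\infty\nabla\bar w\,dt.$$

*Identification of the limit.* Let $\mathsf S(y)=\frac1{4\pi}\big(-I\log|y|+y\otimes y/|y|^2\big)$ be the Stokeslet, and put

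$$Z_T=\int_0^T\bar w\,dt-\mathsf S*(\bar\rho\phi).$$

This field solves the stationary Stokes system with force $-\bar\rho\bar w(T)$. Hence $\Delta^2Z_T=\nabla^\perp\operatorname{curl}(\bar\rho\bar w(T))\to0$ in distributions.

So $\Gamma-\nabla\mathsf S*(\bar\rho\phi)$ is bounded and biharmonic, and therefore constant. The constant is zero, because $\Gamma$ is a uniform limit of $L^2$ functions and $\nabla\mathsf S*(\bar\rho\phi)$ decays at infinity.

Since $y\cdot\phi(y)=0$, differentiating $\mathsf S$ gives

$$\Gamma(0)=\frac1{4\pi}\int\bar\rho\,\frac{\phi\otimes y-y\otimes\phi}{|y|^2}\,dy=\frac{\rho_++\rho_-}4\Big(\int g\,dr\Big)\mathsf R=\mathsf R.$$

This proves (7.3). ∎

Fix $v$ and $a$ as in Lemma 8, and split the evolution (7.1) at time $\tau$. On $[0,\tau]$, every angle advances by at least $a/2$. On $[\tau,1]$ the evolution map is increasing. By Lemma 7 it converges to the map for $v$ as $\lambda\to0$, since $\phi_\lambda\rightharpoonup0$. Letting $\lambda\to0$ and then $\tau\to0$, we obtain

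$$\liminf_{\lambda\to0}F_{v+a\phi_\lambda}(\theta)\ge F_v(\theta+a/2)\qquad(\theta\in\mathbb R). \tag{7.5}$$

### Many vortices

Let $\mathcal Y$ be the Banach space of data in Theorem 3, with $q=2$ when $\mathcal Y=L^2_\sigma$. It embeds continuously in $L^2_\sigma$.

Fix $v_0\in\mathcal V$, $\delta\in(0,1)$, and a tangent direction $\theta_0$ of $\partial D$ at $0$. For large $n$, put $a=\delta n^{-1/q}$ and

$$v_j=v_{j-1}+a\phi_{\lambda_j}\quad(1\le j\le n),\qquad\lambda_{j+1}\le\lambda_j/2.$$

For any such choice of scales,

$$\|v_j-v_0\|_{\mathcal Y}\le Can^{1/q}=C\delta.$$

In $L^2$ this holds because the vortices have disjoint supports. In $\dot B^0_{2,q}$ it follows from $\|\dot\Delta_k\phi_\lambda\|\le C\min(2^k\lambda,(2^k\lambda)^{-1})$.

Thus a single $K$ serves for all $v_j$, and $a\le a_0$ for large $n$. By (7.5), we can choose $\lambda_1,\lambda_2,\dots$ successively so that

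$$F_{v_j}\big(\theta_0+(n-j)a/2\big)\ge F_{v_{j-1}}\big(\theta_0+(n-j+1)a/2\big)-1/n.$$

Chaining these inequalities gives

$$F_{v_n}(\theta_0)-\theta_0\ge\tfrac12\delta\,n^{1-1/q}-\|F_{v_0}-\mathrm{id}\|_\infty-1.$$

The right side tends to infinity because $q>1$. Since $\mathcal V$ is dense in $\mathcal Y$, we have proved

$$\sup_{v\in\mathcal O\cap\mathcal V}\big(F_v(\theta_0)-\theta_0\big)=\infty\qquad\text{for every nonempty open }\mathcal O\subset\mathcal Y. \tag{7.6}$$

### The category argument

For distinct points $x,x'$, let $\Theta_v(t;x,x')$ be the change in a continuous argument of $X_v(s,x')-X_v(s,x)$ over $0\le s\le t$. It is continuous in $(x,x')$.

Choose a countable family of open arcs $I\subset\partial D$, each a graph, such that every subarc of $\partial D$ contains one of them. For $m\in\mathbb N$ set

$$\mathcal F_{I,m}=\{v\in\mathcal Y:\ |\Theta_v(1;x,x')|\le m\ \text{ for all distinct }x,x'\in I\}.$$

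These sets are closed by Lemma 7.

They also have empty interior. Take the origin in $I$. For $v\in\mathcal V$ the flow is $C^1$, so $\Theta_v(1;0,x')\to F_v(\theta_0)-\theta_0$ as $x'\to0$ along $I$ from the side $e_{\theta_0}$. Now apply (7.6).

By Baire's theorem, the complement of $\bigcup_{I,m}\mathcal F_{I,m}$ is a dense $G_\delta$ set. Let $v$ belong to it, and suppose that some subarc of $\partial D_t$ is a graph, with $t>0$. Then $X_v(t)(I)$ is a graph for one of the arcs $I$.

The ordered pairs $x<x'$ in $I$ form a connected set, and the chords of a graph omit one direction. So a continuous argument of the chords is bounded on this set, both at time $0$ and at time $t$. Hence $\Theta_v(t;\cdot,\cdot)$ is bounded on pairs in $I$. But

$$|\Theta_v(t;x,x')-\Theta_v(1;x,x')|\le\Big|\int_t^1\|\nabla u_v\|_\infty\,ds\Big|<\infty$$

by (4.1). So $v\in\mathcal F_{I,m}$ for some $m$, a contradiction. ∎
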